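# The Graham–Pollak problem for hypergraphs of even uniformity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_r(n)$ be the least number of complete $r$-partite $r$-graphs that partition the complete $r$-graph on $n$ vertices. We prove that, for every fixed $k$,
$$f_{2k}(n)=\left(\frac{2}{\binom{2k}{k}}+o(1)\right)\binom nk .$$
Thus Alon's 1986 lower bound is asymptotically tight for every even uniformity. The asymptotics of $f_r(n)$ were previously unknown for every $r\ge4$. We also show that $(\frac12+o(1))n^2$ products of bicliques suffice to partition $E(K_n)\times E(K_n)$, which is optimal.

## 1. Introduction

A *box* with disjoint parts $A_1,\dots,A_r$ is the family of $r$-sets having one element in each part. Let $f_r(n)$ be the least number of boxes that partition $\binom{[n]}r$. Graham and Pollak [7] proved that $f_2(n)=n-1$. Aharoni and Linial posed the problem for larger $r$ (see [1]). Put
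$$c_r=\limsup_{n\to\infty} f_r(n)\Big/\binom n{\lfloor r/2\rfloor}.$$

### Previous results

Alon [1] proved that $f_3(n)=n-2$ and that, for fixed $r$ and $k=\lfloor r/2\rfloor\ge 1$,
$$\left(\frac2{\binom{2k}k}-o(1)\right)\binom nk\le f_r(n)\le(1+o(1))\binom nk. \tag{1}$$
Cioabă, Kündgen and Verstraëte [5] improved lower-order terms. The leading constant in the upper bound was improved as follows.

- Leader, Milićević and Tan [10] proved $c_r\le14/15$ for even $r\ge4$.
- Leader and Tan [11] proved $c_r\le\frac r2(14/15)^{r/4}+o(1)$, and $c_r<1$ for odd $r\ge295$. They asked for the value of $c_4$ and for the decay rate of $c_r$.
- Babu and Vishwanathan [3] lowered $295$ to $113$.
- Babu [2] obtained the best previous bounds in July 2026: $c_4\le11/12$, $c_r\le\frac r{15}(11/12)^{r/4}+o(1)$, and $c_r<1$ for odd $r\ge65$.

These results use $g(n)$, the least number of products of two bicliques that partition $E(K_n)\times E(K_n)$. It was known that
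$$\tfrac12(n-1)^2\le g(n)\le\left(\tfrac{11}{12}+o(1)\right)n^2, \tag{2}$$
by [10] and [2] respectively. It was asked in [10] whether the right constant is $4/5$.

### New results

**Theorem 1.** For every fixed $k\ge2$,
$$f_{2k}(n)=\left(\frac2{\binom{2k}k}+o(1)\right)\binom nk .$$
In particular, $c_4=1/3$, $c_6=1/10$ and $c_8=1/35$.

**Theorem 2.** $g(n)=(\frac12+o(1))n^2$.

**Corollary 3.** As $r\to\infty$ through all integers, $c_r^{1/r}\to1/2$. Moreover, $c_r\le45/49$ for every odd $r\ge9$.

We do not determine $c_r$ for odd $r\ge5$. Whether $c_5<1$ or $c_7<1$ remains open.

### Method and credits

The starting point is an idea of Haviv and Parnas [8, Theorem 3.2]. To partition a block matrix that has ones outside its diagonal blocks, they merge rectangles from different diagonal blocks into one rectangle. The cross terms of a merged rectangle land in the all-one region, and the rest of that region is covered at no extra cost.

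As in [11], we split the vertices into many blocks. Almost all the cost comes from the $2k$-sets that have two vertices in each of $k$ blocks. These families play the role of the diagonal blocks. The sets meeting some block in an odd number of vertices are cheap to cover, and they play the role of the all-one region. We merge boxes from different expensive families and let the cheap region absorb the cross terms.

Sections 2 and 3 carry out the merging with integer coefficients. In algebraic form it is a relative of Pan's trilinear aggregation [12]; see [4] for other savings in direct sums of higher-order tensors. Lemma 6 is in the spirit of Karatsuba multiplication. Section 4 turns the resulting signed identity into a true partition. It lifts subcubes through equality patterns, a device used by Huang and Sudakov [9], following Razborov.

**Notation.** Fix $k\ge2$ and put $\kappa=\binom{2k}k$. The elements of $[2k]$ are called *positions*. A *pairing* $\pi$ is a partition of the positions into $k$ pairs, and $\pi(m)$ is the partner of $m$. A *transversal* of $\pi$ is a set containing exactly one position from each pair. All linear forms have integer coefficients.

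## 2. Merging products of inner products

We use the theorem of Frankl, Rödl and Pippenger (see [6, 13]). For fixed uniformity, a $\Delta$-regular hypergraph with $\Delta\to\infty$ and maximum codegree $o(\Delta)$ has a matching covering a $1-o(1)$ fraction of its vertices.

**Lemma 4.** For every $\varepsilon>0$ there are integers $a,R$, pairings $\pi_1,\dots,\pi_R$ and maps $\mu_1,\dots,\mu_R:[a]\to[2k]$ such that:

1. $2^a\le(1+\varepsilon)2^kR/\kappa$;
2. if $\rho\ne\rho'$ and $S$ is a transversal of both $\pi_\rho$ and $\pi_{\rho'}$, then $\mu_\rho^{-1}(S)\ne\mu_{\rho'}^{-1}(S)$.

*Proof.* Form a hypergraph whose vertices are the pairs $(S,B)$ with $1\in S\subset[2k]$, $|S|=k$ and $B\subseteq[a]$. There are $\kappa2^{a-1}$ vertices. For each pairing $\pi$ and each map $\mu:[a]\to[2k]$, take the edge
$$\{(S,\mu^{-1}(S)) : S\text{ is a transversal of }\pi,\ 1\in S\}.$$
This edge has size $2^{k-1}$. It determines $\pi$. It also determines $\mu$, because any two positions are separated by some transversal containing $1$.

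Every vertex has degree $k!\,k^a$. Distinct vertices with the same $S$ have codegree zero. If $S\ne S'$ both contain $1$, then each of the four cells of their Venn diagram has at most $k-1$ elements. So the codegree of $(S,B)$ and $(S',B')$ is at most $k!(k-1)^a$.

For large $a$ there is therefore a matching of $R$ edges with $2^{k-1}R\ge\kappa2^{a-1}/(1+\varepsilon)$. This gives property 1. Disjointness of the edges gives property 2 when $1\in S$, and the other case follows by taking complements. ∎

In the next lemma each variable belongs to one position. A *simple product* is a product $\ell_1\cdots\ell_{2k}$, where $\ell_m$ is a linear form in the variables of position $m$. An integer multiple of a simple product is again a simple product.

**Lemma 5.** For every $\varepsilon>0$ there are integers $R,D$ and pairings $\pi_1,\dots,\pi_R$ with the following property. For $\rho\in[R]$ and $m\in[2k]$, let $y^{\rho,m}$ be a vector of $D$ variables of position $m$, all these variables being distinct. Then
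$$\sum_{\rho=1}^R\ \prod_{\{m,m'\}\in\pi_\rho}\langle y^{\rho,m},y^{\rho,m'}\rangle \tag{3}$$
is a sum of at most $(1+\varepsilon)^2\,2^kRD^k/\kappa$ simple products.

*Proof.* Take $a,R,\pi_\rho,\mu_\rho$ from Lemma 4, and let $p$ be a large integer.

**An orthogonality relation.** With $\gamma_i=\alpha_1+\dots+\alpha_i$ and $\gamma_0=0$, we have
$$2\sum_{i=1}^p\alpha_i\beta_i=\sum_{i=1}^p\big[(\gamma_i+\beta_i)^2-(\gamma_{i-1}+\beta_i)^2\big]-\gamma_p^2 .$$
Write the right side as
$$\sum_{\omega\in\Omega}w(\omega)\Big(\sum_i\big(\varphi_i^+(\omega)\alpha_i+\varphi_i^-(\omega)\beta_i\big)\Big)^2,$$
where $|\Omega|=2p+1$, $w(\omega)=\pm1$, and the $\varphi_i^\pm(\omega)$ are integers. Comparing coefficients gives, for all $i,j$,
$$\sum_\Omega w\varphi_i^+\varphi_j^-=\delta_{ij},\qquad \sum_\Omega w\varphi_i^+\varphi_j^+=\sum_\Omega w\varphi_i^-\varphi_j^-=0. \tag{4}$$

**The merged products.** Let $\Theta$ be the set of functions $\theta$ that choose a pair $\theta(\rho)\in\pi_\rho$ for every $\rho\in[R]$. For a pair $e\in\pi_\rho$ put
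$$J(\rho,e)=\{h\in[a]:\mu_\rho(h)\in e\}\ \sqcup\ \{\theta\in\Theta:\theta(\rho)=e\}.$$
For each $\rho$, these $k$ sets partition $[a]\sqcup\Theta$.

We first treat vectors of unequal lengths. For $m\in e\in\pi_\rho$, let $z^{\rho,m}$ be a vector of variables of position $m$, indexed by $[p]^{J(\rho,e)}$. Put
$$T_\rho=\prod_{\{m,m'\}\in\pi_\rho}\langle z^{\rho,m},z^{\rho,m'}\rangle .$$
For $\omega\in\Omega^a$ and $\xi\in[p]^\Theta$, define
$$L_{\rho,m}(\omega,\xi)=\sum_i z_i^{\rho,m}\prod_{h:\,\mu_\rho(h)=m}\varphi^+_{i_h}(\omega_h)\prod_{h:\,\mu_\rho(h)=\pi_\rho(m)}\varphi^-_{i_h}(\omega_h).$$
The sum is over those $i\in[p]^{J(\rho,e)}$ with $i_\theta=\xi_\theta$ for all $\theta\in J(\rho,e)\cap\Theta$. Now let
$$T=\sum_{\omega,\xi}w(\omega_1)\cdots w(\omega_a)\prod_{m=1}^{2k}\Big(\sum_{\rho=1}^RL_{\rho,m}(\omega,\xi)\Big).$$
This is a sum of $M_0=(2p+1)^ap^{|\Theta|}$ simple products.

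Expand $T$ into $R^{2k}$ *components* by choosing a summand $\rho_m$ at each position $m$. Each component retains the sum over $\omega$ and $\xi$. Say that position $m$ *sees* $\theta$ if $m\in\theta(\rho_m)$. If it does not, then the $m$th factor is independent of $\xi_\theta$. There are three cases.

*(i) All $\rho_m$ equal the same $\rho$.* By (4), summing over $\omega_h$ forces the two indices $i_h$ to agree. Summing over $\xi_\theta$ does the same for the two indices $i_\theta$. The component is exactly $T_\rho$.

*(ii) Some $\theta$ is seen by at most one position.* The sum over $\xi_\theta$ can be moved inside a single factor. The component is then a sum of $M_0/p$ simple products.

*(iii) Neither (i) nor (ii) holds.* Let $S_\rho=\{m:\rho_m=\rho\}$. The number of positions that see $\theta$ is $\sum_\rho|S_\rho\cap\theta(\rho)|$. Since (ii) fails,
$$\sum_\rho\min_{e\in\pi_\rho}|S_\rho\cap e|\ge2 .$$
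Since (i) fails, each summand is at most $1$. So there are $\rho\ne\rho'$ such that $S_\rho$ meets every pair of $\pi_\rho$ and $S_{\rho'}$ meets every pair of $\pi_{\rho'}$. These two sets are disjoint, so they are complementary $k$-sets. Hence $S=S_\rho$ is a transversal of both pairings.

By Lemma 4, there is an $h$ such that exactly one of $\mu_\rho(h),\mu_{\rho'}(h)$ lies in $S$. Exactly two factors involve $\omega_h$, one in $S$ and one outside $S$. If $\mu_\rho(h)\in S$, both involve it through $\varphi^+$. Otherwise both involve it through $\varphi^-$. By (4), the component is zero.

Subtract the components of type (ii) from $T$. This writes $\sum_\rho T_\rho$ as a sum of at most $M_0(1+R^{2k}/p)$ simple products. Put $D=p^{a+|\Theta|}$. For large $p$, this number is at most $(1+\varepsilon)2^aD$.

**Equal lengths.** For each $\rho$, the lengths of the $k$ inner products in $T_\rho$ have product $D$. Cut the vectors $y^{\rho,m}$ into segments of the corresponding lengths. The $\rho$th summand of (3) becomes a sum of $D^{k-1}$ instances of $T_\rho$. Thus (3) is a sum of $D^{k-1}$ instances of $\sum_\rho T_\rho$, and so of at most $(1+\varepsilon)2^aD^k$ simple products. Property 1 of Lemma 4 completes the proof. ∎

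## 3. A signed decomposition

For a vector $x$ of variables, write $E(x)=\sum_{u<v}x_ux_v$. A *split form of length $D$* is an expression $\sum_{c=1}^D\alpha_c\beta_c$ in linear forms, such that no variable occurs both in some $\alpha_c$ and in some $\beta_{c'}$.

Given disjoint vectors $x^1,\dots,x^k$, a *$D$-product* is a product of $k$ split forms of length $D$, one in each $x^j$.

**Lemma 6.** Let $q$ be a power of two, let $D\ge1$, and let each $x^j$ have $d=q^2D$ variables. Then $\prod_{j=1}^kE(x^j)$ is a sum of

- at most $2^{1-k}q^{2k}$ $D$-products, and
- at most $(k+1)d^k/q$ $1$-products.

*Proof.* Let $G=\mathbb F_2^{\log_2q}$. Index the variables of each vector by $(g,c,i)\in G\times[D]\times[q]$. Put
$$P_g=\sum_c\sum_{i'<i}x_{g,c,i}\,x_{g,c,i'},\qquad P=\sum_gP_g .$$
By decomposing graphs into stars, each of $E$ and $P$ is a sum of at most $d$ split forms of length $1$, and each $P_g$ is a sum of at most $d/q$ such forms. The polynomial $E-P$ describes a complete multipartite graph with $d/q$ parts, so it too is a sum of at most $d/q$ such forms. Replacing $E$ by $P$ one factor at a time shows that $\prod_jE(x^j)-\prod_jP(x^j)$ is a sum of at most $kd^k/q$ $1$-products.

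For $g\ne g'$ we have
$$P_g-P_{g'}=\sum_{i=1}^q\ \sum_{c=1}^D\big(x_{g,c,i}-x_{g',c,i}\big)\Big(\sum_{i'<i}x_{g,c,i'}+\sum_{i'>i}x_{g',c,i'}\Big), \tag{5}$$
because the mixed terms cancel. For each $i$, the sum over $c$ is a split form of length $D$.

For $h\in G$ put
$$C_h=\sum_{g_1+\dots+g_k=h}\ \prod_jP_{g_j}(x^j).$$
Let $h\ne0$. Call two tuples with sum $h$ equivalent if one arises from the other by adding $h$ to an even number of entries. There are $2^{1-k}q^{k-1}$ classes. Summing over one representative of each class gives
$$C_h-C_0=\sum_{(g_1,\dots,g_k)}\ \prod_j\big(P_{g_j}(x^j)-P_{g_j+h}(x^j)\big).$$
Indeed, the positive terms of the expansion run once through the tuples with sum $h$, and the negative terms run once through those with sum $0$. By (5), $C_h-C_0$ is a sum of $2^{1-k}q^{2k-1}$ $D$-products.

Finally,
$$\prod_jP(x^j)=qC_0+\sum_{h\ne0}(C_h-C_0).$$
The polynomial $qC_0$ is a sum of at most $q^{k-1}(d/q)^k=d^k/q$ $1$-products, since the scalar $q$ can be absorbed into a linear form. ∎

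Now take $s$ disjoint *blocks* $x^1,\dots,x^s$, each consisting of $d$ variables.

**Definition.** A *gadget* consists of a set of blocks, a pair $e(b)\subset[2k]$ of positions for each of these blocks $b$, and a list of *terms* $\ell_1\cdots\ell_{2k}$. Each term must satisfy two conditions:

- $\ell_m$ is a nonzero linear form in the variables of those blocks $b$ of the gadget for which $m\in e(b)$;
- no variable occurs in two factors.

An *$(s,d)$-scheme* is a family of gadgets, any two sharing at most $k$ blocks, whose terms add up to
$$\sum_{K\in\binom{[s]}k}\ \prod_{b\in K}E(x^b). \tag{6}$$

**Proposition 7.** For every $\delta>0$ there is $d\ge1/\delta$ such that, for all large $s$, there is an $(s,d)$-scheme with at most $(2/\kappa+\delta)\binom skd^k$ terms.

*Proof.* Take $\varepsilon$ small, and take $R,D,\pi_\rho$ from Lemma 5. Let $q$ be a large power of two and put $d=q^2D$.

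**One gadget.** Let $K_1,\dots,K_R$ be pairwise disjoint $k$-sets of blocks. Assign the $k$ pairs of $\pi_\rho$ to the $k$ blocks of $K_\rho$. Apply Lemma 6 to each $K_\rho$, and arrange the resulting $D$-products into groups containing one product for each $\rho$.

The sum of each group is an instance of (3): for a split form $\sum_c\alpha_c\beta_c$ on a block with pair $\{m,m'\}$, substitute $(\alpha_c)_c$ for $y^{\rho,m}$ and $(\beta_c)_c$ for $y^{\rho,m'}$. Since the forms are split, the nonzero simple products given by Lemma 5 become valid terms. The nonzero $1$-products are already valid terms. We obtain a gadget with sum $\sum_\rho\prod_{b\in K_\rho}E(x^b)$ and with at most
$$\left(\frac{2(1+\varepsilon)^2}\kappa+\frac{k+1}q\right)Rd^k$$
terms.

**Packing the gadgets.** Choose a maximal collection of such tuples $(K_1,\dots,K_R)$ subject to two conditions: no $k$-set is used twice, and the unions of any two tuples share at most $k$ blocks. We claim that, for large $s$, at most $\varepsilon\binom sk$ of the $k$-sets are unused.

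Otherwise there are $\Omega(s^{Rk})$ tuples of pairwise disjoint unused $k$-sets. The unions already chosen contain $O(s^k)$ sets of size $k+1$ in total. Each such set lies in the union of $O(s^{Rk-k-1})$ tuples. So only $O(s^{Rk-1})$ tuples are forbidden, contradicting maximality.

Give each unused $k$-set its own gadget on just those $k$ blocks, using at most $d^k$ products of stars. The resulting scheme has at most
$$\left(\frac{2(1+\varepsilon)^2}\kappa+\frac{k+1}q+\varepsilon\right)\binom skd^k$$
terms, which suffices for small $\varepsilon$ and large $q$. ∎

## 4. From a signed decomposition to a partition

### 4.1 Three tools

The $j$-subsets of an ordered $n$-set can be partitioned into at most $n^{\lfloor j/2\rfloor}$ boxes, by fixing their second, fourth, … elements. Taking products gives the following.

**Standard bound.** Given disjoint $n$-sets $V_i$, the family of sets having exactly $r_i$ elements in each $V_i$ can be partitioned into at most $n^{\sum_i\lfloor r_i/2\rfloor}$ boxes.

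We also need a version for coordinates.

**Lemma 8.** Let a fixed finite set $I$ be partitioned into classes. Suppose that membership of $y$ in $Y\subseteq[N]^I$ depends only on which equalities $y_i=y_j$ hold within classes. Then $Y$ is a disjoint union of $O(N^{\sum_C\lfloor|C|/2\rfloor})$ Cartesian products of subsets of $[N]$, where the sum is over the classes $C$.

*Proof.* In each class, sort the coordinates by value, breaking ties by index. Record the resulting order and which consecutive values are equal. There are boundedly many records, and the record determines membership in $Y$.

Next fix the values of the second, fourth, … coordinates in each class. No two of the remaining coordinates are consecutive, so they range independently over intervals. ∎

The *sign* of a binary vector $\sigma$ is $(-1)^{\sum_i\sigma_i}$. A *domino* is a pair of binary vectors that differ in exactly one coordinate. A set is *tileable* if it is a disjoint union of dominoes.

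**Lemma 9.** If $Z\subset\{0,1\}^n$ has fewer than $n$ elements and their signs sum to zero, then $\{0,1\}^n\setminus Z$ is tileable.

*Proof.* Call the dominoes in the last direction *rungs*. They are the vertices of an $(n-1)$-dimensional cube graph, which is $(n-1)$-connected. Let $A$ be the set of rungs that have only their positive point in $Z$, and $B$ the set of rungs that have only their negative point in $Z$. Then $|A|=|B|$.

Delete the rungs contained in $Z$. Since $|Z|\le n-1$, the remaining graph is $|A|$-connected. By Menger's theorem it contains $|A|$ vertex-disjoint paths joining $A$ to $B$.

Along each path, match the negative point of each rung except the last to the positive point of the next rung. This covers exactly the points outside $Z$ in the rungs of that path. All other undeleted rungs avoid $Z$ and are themselves dominoes. ∎

### 4.2 The lifting

**Proposition 10.** Suppose there is an $(s,d)$-scheme with $M$ terms. Then there is an integer $t$ such that, with $\nu=N^{2t}$ and $N\to\infty$,
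$$f_{2k}(sd\nu)\le\left(M+2k\binom skd^{k-1}+O_k(s^{k-1}d^k)+o(1)\right)\nu^k .$$

*Proof.* The scheme is fixed throughout, and $N$ is large.

**Step 1: labels.** Let $L$ be the sum of the absolute values of all coefficients in all factors of all terms. Take a sufficiently large $t>L^{2k}+1$.

If a variable $u$ occurs with coefficient $\lambda\ne0$ in a factor of a term $\tau$, choose a set $\Lambda(\tau,u)\subset\{0,1\}^t$ of $|\lambda|$ vectors, each having the sign of $\lambda$. Call these vectors *labels of $\tau$*. We choose the sets $\Lambda(\tau,u)$ pairwise disjoint, with every label nonzero and having first bit $0$.

**Step 2: lifted boxes.** Replace each variable $u$ by a *fibre*
$$V_u=\{u\}\times[N]^t\times[N]^t$$
of $\nu$ vertices. Each block now has $d\nu$ vertices, and there are $sd\nu$ vertices in all.

The two vectors in $[N]^t$ carried by a vertex $v$ are its *halves*. Relative to a gadget in which the block of $v$ has pair $\{m,m'\}$ with $m<m'$, write $v[m]$ for the first half and $v[m']$ for the second. For vectors $y,y'$, let $\operatorname{diff}(y,y')$ be the binary vector marking the coordinates where they differ.

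For each term $\tau=\ell_1\cdots\ell_{2k}$ and each $\xi=(\xi_1,\dots,\xi_{2k})\in([N]^t)^{2k}$, define a *lifted box* $B(\tau,\xi)$. Its $m$th part consists of all $v\in V_u$ such that $u$ occurs in $\ell_m$ and
$$v[m]=\xi_m,\qquad \operatorname{diff}(v[m'],\xi_{m'})\in\Lambda(\tau,u). \tag{7}$$
Here $\{m,m'\}$ is the pair of the block of $u$ in the gadget of $\tau$. The parts are disjoint because no variable occurs in two factors. There are $M\nu^k$ lifted boxes.

**Step 3: the lifted boxes are disjoint.** Suppose a $2k$-set $W$ lies in both $B(\tau,\xi)$ and $B(\tau',\xi')$. It has at most two vertices in each block. We first show that $\tau=\tau'$.

Suppose $W$ has two vertices in some block. By (7), the diff of their first halves is a label of both $\tau$ and $\tau'$. Hence $\tau=\tau'$.

Otherwise $W$ meets $2k>k$ blocks, so $\tau$ and $\tau'$ lie in the same gadget. Form a multigraph on the positions, with one edge for each $v\in W$, namely the pair of the block of $v$. It has $2k$ vertices and $2k$ edges, so it contains a cycle, possibly of length two. Fix a position $m$ on this cycle, and let $v,v'$ be the two cycle edges at $m$.

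Orient each edge away from the position whose part contains it in $B(\tau,\xi)$. Every position has outdegree one, so the cycle is directed. Thus one of $v,v'$ leaves $m$ and the other enters $m$. By (7), $\operatorname{diff}(v[m],v'[m])$ is a label of $\tau$. The same argument shows that it is a label of $\tau'$, so again $\tau=\tau'$.

Given $\tau$, the fibre of a vertex determines its part. Then (7) determines $\xi$ from $W$, so $\xi=\xi'$.

**Step 4: what the lifted boxes cover.** The *profile* of a $2k$-set is the multiset of variables underlying its vertices. The number of profiles does not depend on $N$. Call a profile $U$ *touched* if some lifted box contains a set with that profile.

A touched profile consists of $2k$ distinct variables. So the sets with this profile are identified with $[N]^{4kt}$, and Cartesian products in this space are boxes.

Using a gadget that touches $U$, partition the $4kt$ coordinates into $2kt$ nonempty classes. The class $(m,i)$ consists of the $i$th coordinates of all halves $v[m]$. This partition does not depend on the gadget:

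- if $U$ meets more than $k$ blocks, the gadget is unique;
- if $U$ meets exactly $k$ blocks, the classes just pair the corresponding coordinates of the two vertices in each block.

In (7), $\xi_m$ equals the half $v[m]$ of the vertex $v$ in part $m$. So whether a set with profile $U$ is covered depends only on equalities within classes.

Call a touched profile $U$ *regular* if all classes have size two. A set with this profile then has a *pattern* in $\{0,1\}^{2kt}$, marking the classes whose two coordinates differ.

*Claim.* For regular $U$, the covered sets are exactly those whose pattern lies in a set $Z_U$, where $|Z_U|\le L^{2k}$. The signs of the elements of $Z_U$ sum to the coefficient of the monomial $\prod_{u\in U}u$ in (6).

To prove this, note that a term $\tau$ contributes to this monomial exactly when $U$ has one variable in each factor of $\tau$. Its contribution is then the product of the $2k$ coefficients.

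By regularity, at each position $m$ exactly one other half is compared with $\xi_m$ in (7). So the boxes $B(\tau,\xi)$ together cover exactly the patterns formed by choosing one label from each $\Lambda(\tau,u)$, $u\in U$, and placing it at the position where the corresponding comparison is made. The signs of these patterns sum to the product of the coefficients. Different terms give different patterns, and each pattern is a concatenation of $2k$ labels. This proves the claim.

For regular $U$, the sets whose pattern lies in a given domino can be partitioned into $O(N^{2kt-1})=o(\nu^k)$ boxes. To see this, split the class on which the two patterns differ into two singletons, and apply Lemma 8. Consequently,
$$\text{any tileable set of patterns costs }o(\nu^k)\text{ boxes.} \tag{8}$$

**Step 5: completing the partition.** We partition the uncovered $2k$-sets in three groups.

*(a) Sets meeting some block in an odd number of vertices.* We treat each profile $U$ separately.

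- If $U$ is untouched, then some fibre is met an odd number of times. The standard bound, applied to the fibres, gives at most $\nu^{k-1}$ boxes.
- If $U$ is touched but not regular, then some class is a singleton, because the classes are nonempty and have average size two. Lemma 8 partitions the uncovered sets into $O(N^{2kt-1})$ boxes.
- If $U$ is regular, then its coefficient in (6) is zero. By the claim and Lemma 9, the complement of $Z_U$ is tileable, and (8) applies.

So group (a) costs $o(\nu^k)$ boxes in total.

*(b) Sets meeting every block evenly, and meeting fewer than $k$ blocks.* Such a set has at least four vertices in some block, so it is uncovered. The standard bound, applied to the blocks, gives $O_k(s^{k-1})(d\nu)^k$ boxes.

*(c) Sets with two vertices in each of $k$ blocks.* A pair of vertices in one block has a pattern in $\{0,1\}^{2t}$, namely the diff of their coordinate vectors. Let $\iota_1,\iota_2$ be the first two unit vectors of this cube. Call the pair *bad* if its pattern is $\iota_1$ or its two vertices lie in the same fibre. No covered set contains a bad pair, since labels have first bit $0$ and touched profiles have no repeated variable.

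In one block, the pairs with pattern $\iota_1$ form a blow-up of a graph on $\nu$ vertices. They can therefore be partitioned into at most $\nu$ bicliques. The other bad pairs form, in each fibre, a complete multipartite graph with $\nu/N$ parts. So all bad pairs of a block need at most $\nu+d\nu/N\le2\nu$ bicliques.

Any graph on a block can be partitioned into at most $d\nu$ stars. Classify the sets that contain a bad pair by the first block in which one occurs. Taking products partitions these sets into at most
$$\binom sk\,k\cdot2\nu\,(d\nu)^{k-1}$$
boxes.

It remains to treat the uncovered sets with no bad pair. Fix a profile $U$ with two distinct variables in each of $k$ blocks. Its coefficient in (6) is $1$, so it is touched, and it is regular. Put
$$\Gamma=\{0,1\}^{2t}\setminus\{\iota_1\},\qquad H=\{\sigma\in\{0,1\}^{2t}:\sigma_1=0\}.$$
Then $Z_U\subseteq H^k$, and the remaining patterns form $\Gamma^k\setminus Z_U$. We show that this set is tileable.

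The sets $H$ and $\Gamma'=\Gamma\setminus(H\cup\{\iota_1+\iota_2\})$ are tileable in direction $2$. The set $\Gamma\setminus\{0\}$ is tileable in direction $1$. Now $\Gamma^k\setminus H^k$ is the disjoint union of the point $(\iota_1+\iota_2,0,\dots,0)$ and the three sets
$$H\times(\Gamma^{k-1}\setminus H^{k-1}),\qquad \Gamma'\times\Gamma^{k-1},\qquad \{\iota_1+\iota_2\}\times(\Gamma^{k-1}\setminus\{0\}).$$
The first two sets have a tileable factor. The third is tileable after splitting $\Gamma^{k-1}\setminus\{0\}$ according to its first nonzero entry.

Match the leftover point with $z_0=(\iota_2,0,\dots,0)\in H^k$. Since labels are nonzero, $z_0\notin Z_U$. By the claim, the signs in $Z_U\cup\{z_0\}$ sum to $1-1=0$. The cube $H^k$ has dimension $k(2t-1)>L^{2k}+1$, so Lemma 9 tiles $H^k\setminus(Z_U\cup\{z_0\})$.

Thus $\Gamma^k\setminus Z_U$ is tileable, and by (8) it costs $o(\nu^k)$ boxes. Adding the lifted boxes to the boxes from (a), (b) and (c) proves the proposition. ∎

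## 5. Proofs of the main results

**Proof of Theorem 1.** The lower bound is (1). For the upper bound, combine Propositions 7 and 10. For $n=sdN^{2t}$ and $N\to\infty$, they give
$$f_{2k}(n)\le\left(\frac2\kappa+\delta+O_k\Big(\frac1d+\frac1s\Big)+o(1)\right)\binom nk .$$
The function $f_{2k}$ is nondecreasing, and the ratio of consecutive values of $sdN^{2t}$ tends to $1$. So the same bound holds as $n\to\infty$ through all integers. Here $d\ge1/\delta$, and $s$ may be taken arbitrarily large. Hence $c_{2k}\le2/\kappa+O_k(\delta)$ for every $\delta>0$. ∎

**Proof of Theorem 2.** The lower bound is (2). Apply Lemma 6 with $k=2$, $D=1$ and $d=q^2$. It gives a $(2,d)$-scheme consisting of one gadget, with pairs $\{1,2\}$ and $\{3,4\}$, and with at most $(\frac12+\frac3q)d^2$ terms.

For this scheme, every lifted box in Proposition 10 is a product of two bicliques, one in each block. The same is true of every box used in Step 5(c). Together these boxes partition the sets with two vertices in each block. Therefore
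$$g(d\nu)\le\left(\frac12+\frac3q+\frac4d+o(1)\right)(d\nu)^2 .$$
Use monotonicity as before, and then let $q\to\infty$. ∎

**Proof of Corollary 3.** Put $f_0=f_1=1$ and $c_0=c_1=1$. Splitting the vertex set into two halves gives
$$f_{2k+1}(2n)\le2\sum_{j=0}^kf_{2j+1}(n)f_{2k-2j}(n).$$
Divide by $(2n)^k/k!$, take upper limits, and move the term $j=k$ to the left:
$$(2^{k-1}-1)\,c_{2k+1}\le\sum_{j<k}\binom kj c_{2j+1}\,c_{2k-2j}. \tag{9}$$

For $k=4$, Theorem 1 and the bound $c_r\le1$ give
$$7c_9\le\tfrac1{35}+\tfrac4{10}+\tfrac63+4=\tfrac{45}7 .$$
Fixing the second vertex of each set gives $f_{r+2}(n)\le\sum_{i<n}f_r(i)$, as in [10]. Hence $c_{r+2}\le c_r$, and $c_r\le45/49$ for all odd $r\ge9$.

For the decay rate, put $a_k=4^kc_{2k+1}$. Theorem 1 and $\binom{2i}i\ge4^i/(2i+1)$ give $4^ic_{2i}\le4i+2$. So (9) yields
$$(2^{k-1}-1)\,a_k\le(4k+2)\sum_{j<k}\binom kj a_j .$$
Fix $\gamma>1$. For all large $k$ we have $(4k+2)(1+\gamma)^k\le(2^{k-1}-1)\gamma^k$. Induction therefore gives $a_k=O(\gamma^k)$. Since $\gamma>1$ was arbitrary, this bound, Theorem 1 and the lower bound in (1) show that $c_r^{1/r}\to1/2$. ∎
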